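\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\numberwithin{equation}{section}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}\newcommand\cG{\mathcal G}\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}\newcommand\cO{\mathcal O}\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}\newcommand\cS{\mathcal S}\newcommand\cT{\mathcal T}
\newcommand\PP{\mathbb P}\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}
\newcommand\gm{\mathbb G_{\mathrm m}}\newcommand\RG{R\Gamma}
\DeclareMathOperator\CH{CH}\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Ext{Ext}
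\DeclareMathOperator\Pic{Pic}\DeclareMathOperator\Cone{Cone}

\title{Linear series and the Chow ring of $\cM_{11}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Mumford \cite{Mum} singled out the classes $\kappa_i$ on the moduli stack $\cM_g$ of smooth curves. They generate the tautological subring $R^*(\cM_g)$ of the rational Chow ring, and a basic question is when this subring is everything. This is so for $g\le 9$, by work of Mumford, Faber \cite{Fab1}, Izadi \cite{Iza}, Penev and Vakil \cite{PV}, and Canning and Larson \cite{CL1}. These results rest on stratifications by stacks with explicit presentations. So do finer results in small genus, such as Pernice's description of the Chow ring of $\overline{\cM}_3$ with $\mathbb Z[1/6]$-coefficients \cite{Per}.

The pattern fails in genus $12$, where van Zelm \cite{vZ} proved that the bielliptic locus is not tautological. Canning and Larson asked about the two genera in between, and proved that classes supported on the bielliptic locus of $\cM_{11}$ are tautological \cite{CL2}. See \cite{Lar} for a recent survey. We answer their question in genus $11$.

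\begin{main}
Over $\CC$, the rational Chow ring of $\cM_{11}$ is tautological. It is a Gorenstein algebra generated by $\kappa_1,\kappa_2,\kappa_3$. Its graded pieces of codimension $0,\dots,9$ have dimensions
\[1,\ 1,\ 2,\ 3,\ 4,\ 4,\ 3,\ 2,\ 1,\ 1,\]
and it vanishes in codimension at least $10$.
\end{main}

\subsection*{Linear series and the strategy of the proof}
The general curve of genus $11$ has gonality $7$, while the structure theorems for covers used in \cite{CL1} stop at degree $5$. The known unirational parametrizations, such as that of Chang and Ran \cite{CR}, describe an unspecified open subset. For Chow groups one has to account for every curve.

We divide the curves according to whether they carry a $g^2_9$. Apart from some special covers, those which do have a plane model of degree at most $9$. The hard case is that of models with only $A_r$-singularities, possibly after blowing up one point, because the singularities need not impose independent conditions. We exchange the roles of the singular scheme and of the equation, and obtain a linear problem of constant rank.

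On a curve without a $g^2_9$, every $g^1_7$ is residual to an embedding in $\PP^4$. Curves on a quadric, which form the divisor studied by Farkas and Ortega \cite{FO}, are handled by resolutions of Beilinson type. Any other curve is encoded by seven points and a Lagrangian subspace of a quadratic space of dimension $42$. This construction was suggested by the work of Eisenbud, Popescu and Walter on subcanonical subschemes of codimension three \cite{EPW}. It plays the part that Mukai's models play in lower genus.

\subsection*{Future prospects}
We do not treat genus $10$, marked points, the boundary or torsion. Since our strata have explicit presentations, it would be interesting to know which primes must be inverted for the theorem to hold, in the spirit of \cite{Per}.

\subsection*{Outline of the paper}
Section 1 sets up tautological classes on stacks of linear series. Section 2 treats special covers, Section 3 plane models, and Section 4 curves in $\PP^4$. Section 5 assembles the proof. The appendix contains four lemmas on auxiliary stacks.

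\section{Tautological classes on stacks of linear series}

We work over $\CC$, with rational Chow groups. Put $\cM=\cM_{11}$ and let $\pi\colon\cC\to\cM$ be the universal curve. Let $\cP^d$ be the stack of pairs $(C,L)$, with $\deg L=d$, together with a trivialization of the Deligne pairing $\langle L,\omega_C\rangle$. It is a finite gerbe over the relative Picard scheme, so it is smooth and proper over $\cM$.

\begin{definition}
On a fibre product $\cP^{d_1}\times\dots\times\cP^{d_k}\times\cC^n$ over $\cM$, the \emph{tautological ring} is generated by the cotangent classes $\psi_i$, the diagonals $\Delta_{ij}$, the classes $c_1(L_j|_{p_i})$, and the pushforwards by $\pi$ of monomials in $c_1(\omega)$ and the $c_1(L_j)$. A \emph{standard stack} is obtained from such a product by successively taking Grassmann bundles of vector bundles with tautological Chern classes. At each step we add the Chern classes of the universal subbundle to the tautological ring. On substacks we use the restricted classes.
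\end{definition}

\begin{lemma}\label{push}
If $X$ is standard, pushforward along $X\times_\cM\cC\to X$ and along $X\to\cM$ preserves tautological classes.
\end{lemma}

\begin{proof}
For marked points this follows from the self-intersection formula for a diagonal, and for Grassmann bundles it is classical. For a factor $\cP^d$, consider the surjection $a\colon\cC^N\to\Pic^d$ given by $\sum q_i-mK_C$, with $m\gg0$. Tautological classes pull back to tautological classes, and $a_*(\sum\psi_i)^{N-11}$ is a positive multiple of the fundamental class. So we may replace $\cP^d$ by $\cC^N$.
\end{proof}

A \emph{locus} in an open substack $X^\circ$ of a standard stack $X$ is a closed substack obtained in finitely many steps. Each step takes the zero scheme of a section of the restriction of a bundle on $X$ with tautological Chern classes. A locus has an expected dimension, which bounds the dimension of each component from below. It also has a virtual class, whose pushforward to $X^\circ$ is tautological. If the dimension is the expected one, the virtual class is a positive combination of the components \cite[Chapter 14]{Ful}.

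For example, the stack $\cG^r_d$ of linear series $(L,V)$ is a locus of expected dimension $41-(r+1)(11-d+r)$. Indeed, pushing forward the resolution of $L$ that starts with $L\to L\otimes\omega^m\otimes H^0(\omega^m)^*$ gives $R\pi_*L=[E^0\to E^1]$. The $E^i$ have tautological Chern classes by Grothendieck--Riemann--Roch (GRR), and $\cG^r_d$ is a zero scheme in a Grassmann bundle of $E^0$.

When we describe the Chow ring of a locus, we give it the reduced structure. The next lemma is the projection formula applied to the virtual class, or in (b) to its refined pullback.

\begin{lemma}\label{locus}
Let $Y\subset X^\circ$ be a locus.
\begin{itemize}
\item[(a)] Suppose that $Y$ is smooth and irreducible of the expected dimension, with tautological Chow ring. Then all classes supported on $Y$ are tautological.
\item[(b)] Let $\phi\colon Y\to\mathfrak B$ be a map to a smooth quotient stack whose classes pull back to tautological classes, and let $\Sigma\subset\mathfrak B$ be smooth and closed. Suppose that $\phi^{-1}(\Sigma)$ is smooth and irreducible of the expected dimension, and that its Chow ring is generated by tautological classes and classes from $\Sigma$. Then all classes supported on $\phi^{-1}(\Sigma)$ are tautological.
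\end{itemize}
\end{lemma}

We call a closed substack $T\subset\cM$ \emph{good} if all classes supported on it are tautological. Suppose that $T$ is good, that $U=\cM\smallsetminus T$, and that $Y\subset X|_U$ is closed and supports only tautological classes. Then the union of $T$ with the image of $Y$ is good. This follows from Lemma \ref{push}, excision, and the surjectivity of pushforward along proper surjections. \emph{Throughout, $U$ denotes the complement of the good substack obtained so far, and we work over $U$.}

\begin{remark}\label{surj}
Pullback of Chow groups is surjective along open immersions, $\gm$-torsors, finite gerbes, affine bundles and vector bundle stacks \cite{Kre}. We use this without comment. In particular, we may forget trivializations of line bundles on the base when we look for generators.
\end{remark}

\section{Special covers}

In this section we remove all curves on which a $g^2_d$ with $d\le9$ can fail to be birational.

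\subsection{Description of the tetragonal locus}
The union of the locus of gonality at most $3$ and the bielliptic locus is good, by \cite[(1.1)]{CL1} and \cite[Theorem 1.1]{CL2}. We start from there and follow the method of \cite{CL1}.

\begin{proposition}\label{tetra}
The locus of curves of gonality at most $4$ is good.
\end{proposition}

\begin{proof}
Over $U$, the locus $\cG^1_4$ parametrizes covers $\alpha\colon C\to\PP^1$ of degree $4$, and is smooth and irreducible of the expected dimension $25$. By \cite{CE}, such a cover is given by bundles $E,F$ on $\PP^1$ of ranks $3,2$ and degree $14$, an isomorphism of their determinants, and a map $F\to\Sym^2E$ cutting out $C$. We have $\alpha_*\cO_C=\cO\oplus E^\vee$ and $\Sym^2E/F=\alpha_*\omega_\alpha^2$. So the classes of $E$ and $F$, in the sense of Lemma \ref{P1}, are tautological by GRR.

Let $e_1\le e_2\le e_3$ and $f_1\le f_2$ be the splitting types. The curve has equations $q_1,q_2$, and the coefficient of $x_ix_j$ in $q_k$ has degree $e_i+e_j-f_k$. If $e_1\le2$, then twice the pencil has at least four sections. It is not birational by Castelnuovo's bound, so $C$ is hyperelliptic or bielliptic. Hence $e_1\in\{3,4\}$.

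Since $x_3$ does not divide $q_2$, we have $f_2\le2e_2\le10$. If $f_2=10$, then $q_2$ does not involve $x_1$, and the coefficient of $x_1^2$ in $q_1$ has positive degree. Over a zero of that coefficient, $C$ is singular at $[1:0:0]$. So $f_2\le\min(2e_2,9)$.

If $e_1=4$, then $\Ext^1(F,\Sym^2E)=0$. So this open part of $\cG^1_4$ has tautological Chow ring by Lemma \ref{P1}.

If $e_1=3$, let $N$ be a quotient of $E$ of degree $3$. The induced map $\varphi\colon F\to N^2$ is nonzero, as $C$ contains no section. Thus $f_2\ge8$ and $e_2\ge4$, so $N$ is unique and $e_1+e_2-f_2\ge-1$. This part of $\cG^1_4$ is the preimage of the stack $\Sigma$ of extensions $0\to E'\to E\to N\to0$, where the summands of $E'$ have degree at least $4$. Among bundles with $e_1\ge3$ and $e_2\ge4$, the stack $\Sigma$ is smooth and closed of codimension $3$.

Over $\Sigma$, the pair $(F,\varphi)$ is an extension $0\to N^{-2}\to F^\vee\to Q\to0$ with $Q$ coherent. The lifts of $\varphi$ to $\Sym^2E$ form an affine bundle, because $\Ext^1(F,E'\cdot E)=0$. Hence the preimage of $\Sigma$ is smooth and irreducible. It has codimension $3$ by additivity of Euler characteristics. Its Chow ring is generated by the classes of $E',N,Q$, so Lemma \ref{locus}(b) applies. We then apply Lemma \ref{locus}(a) to the complement.
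\end{proof}

\subsection{Covers of plane quartics and cubics}

\begin{proposition}\label{covers}
The locus of Proposition \ref{tetra} remains good after adding the double covers of smooth plane quartics and the triple covers of curves of genus $1$.
\end{proposition}

\begin{proof}
\emph{Double covers.} In the projectivization of $\Sym^4V$ over $\cG^2_8$, let $Y$ be the locus where the quartic form maps to zero in $H^0(L^4)$. Its expected dimension is $26+14-22=18$. As the gonality is at least $5$, it parametrizes double covers of smooth plane quartics $X$. These are given by a line bundle $\eta$ of degree $6$ and a section of $\eta^2$. So $Y$ is smooth and irreducible of dimension $6+3+9=18$, and its Chow ring comes from the stack $\mathfrak P$ of pairs $(X,\eta)$.

Over $\mathfrak P$, consider six points of $X$ and a line in $H^0(\eta)$ vanishing on their sum. These data form a stack which is proper and surjective over $\mathfrak P$. It is a regular zero scheme in $X^6\times\PP H^0(\eta)$, and is isomorphic to the product of $B\gm$ with the sixth power of the universal quartic. The Chow ring of $\cM_{3,n}$ is tautological for $n\le11$ \cite[Theorem 1.4]{CL3}. Stratifying by diagonals and pushing forward, we find that $\CH^*(\mathfrak P)$ is generated by fibre integrals of monomials in $c_1(\omega_X)$ and $c_1(\eta)$. On $C$, these two classes become $c_1(L)$ and $c_1(\omega_C)-c_1(L)$, up to tautological classes from the base. So Lemma \ref{locus}(a) applies.

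\emph{Triple covers.} The same construction with $\Sym^3V$ over $\cG^2_9$ gives a locus $Y$ of expected dimension $29+9-17=21$. Let $\cT$ be the stack of triple covers $C\to E$ with $E$ of genus $1$. Then $Y\to\cT$ has fibres $\Pic^3(E)$.

A point of $\cT$ is given by a bundle $\cE$ on $E$, of rank $2$ and degree $10$, and a section of $\Sym^3\cE\otimes\det\cE^\vee$ \cite{CE}. As $C$ is irreducible, every quotient line bundle of $\cE$ has degree at least $4$, so $H^1(\Sym^3\cE\otimes\det\cE^\vee)=0$. Thus $\cT$ is open in a vector bundle over an open substack of the stack of pairs $(E,\cE)$, and is smooth and irreducible of dimension $20$. So $[Y]$ is tautological. The divisor class $\pi_*c_1(L)^2$ has nonzero degree on the fibres of $Y\to\cT$. Hence $[\cT]$ pushes forward to a tautological class on $U$.

It remains to show that $\kappa_1$ generates $\CH^*(\cT)$. Put $c_i=c_i(\cE)$ and let $\zeta$ be the hyperplane class of $\PP\cE$, so that $[C]=3\zeta-c_1$. The relative canonical class of $E$ vanishes. As $C$ is smooth, the first jet of its equation vanishes nowhere, which gives
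\[0=\zeta(3\zeta-c_1)^2=(4c_1^2-9c_2)\zeta-3c_1c_2.\]
So $c_2=\frac49c_1^2$. Pass to the finite \'etale cover of $\cT$ on which we choose $o\in E$ with $\det\cE\simeq\cO(10o)$ on fibres. There $c_1=10o+u$, with $u$ a class on the base. By Lemma \ref{ell} and the equality $\CH^*(\cM_{1,1})=\QQ$, every class from $\cT$ becomes a polynomial in $u$. Finally, $\kappa_1$ is the pushforward of $\zeta^2(3\zeta-c_1)$, which is $\frac{40}3u$.
\end{proof}

\section{Plane models}

On the remaining curves, the moving part of every $g^2_d$ with $d\le9$ is birational, and so $d\ge7$. We treat $d=7,8,9$ in this order, enlarging the good substack each time. Thus we may assume that all points of $\cG^2_d$ are complete and base point free, and we regard them as maps $f\colon C\to\PP^2$.

\subsection{Singularities imposing independent conditions}
The \emph{type} of $f$ is the sequence $m=(m_1\ge\dots\ge m_r\ge2)$ of multiplicities of the singular points of $f(C)$, including the infinitely near ones. We order types lexicographically.

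\begin{proposition}\label{severi}
Let $d\le8$, or let $d=9$ and $m>(3,2^{14})$. The maps of type at least $m$ form a closed substack of $\cG^2_d$, and all classes supported on it are tautological.
\end{proposition}

\begin{proof}
We use descending induction on $m$, and let $Y_0\subset\cG^2_d$ be the complement of the larger types. We adapt Kleiman's method of iteration \cite{Kle} to construct stacks $Y_k$, proper over $Y_0$. They carry surfaces $S_k$, obtained from the plane by $k$ blowups, and lifts $f_k\colon C\to S_k$.

A point of $Y_k$ is a point of $Y_{k-1}$ together with an ordered divisor $D_k=p_{k1}+\dots+p_{km_k}$ contained in $f_{k-1}^{-1}(x_k)$, where $x_k=f_{k-1}(p_{k1})$. This containment is an equality, since otherwise $f$ would have type larger than $m$. So $f_{k-1}$ lifts, in families, to the blowup $S_k$ of $x_k$, and the exceptional divisor $E_k$ pulls back to $D_k$.

We construct a virtual class on $Y_k$ by adding one point $p$ at a time. The condition $f_{k-1}(p)=x_k$ is the preimage of a regular embedding of codimension $2$. It holds on the Cartier divisor where $p$ meets the points of $D_k$ already chosen. We take the residual scheme and the residual class \cite[Theorem 9.2]{Ful}. Locally this means dividing both equations by the equation of the divisor.

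The class of the diagonal of $S_{k-1}$ is that of the diagonal of the plane minus $\sum E_i\times E_i$. So the residual intersection formula shows that the new class is tautological on the ambient standard stack. The expected dimension of $Y_k$ is $3d+2-\sum_{i\le k}(m_i-2)$. The image of $Y_r$ in $Y_0$ is the set of maps of type $m$, which is therefore closed.

Let $\cS_m$ be the stack of $r$-fold iterated blowups $S$ of a plane, together with a smooth curve $C\in|dH-\sum m_iE_i|$ belonging to $U$. Then $Y_r\to\cS_m$ is finite and surjective. We claim that $H^1(S,\cO(C))=H^0(C,K_S|_C)^*$ vanishes. We have $K_S\cdot C=\sum m_i-3d$. This is negative unless $d=9$ and $m=(3,3,2^{11})$, when it equals $1$. In that case, suppose that $K_S|_C=\cO(p)$. Then $\omega_C(p)$, which has a base point, is the restriction of the globally generated bundle $3H-E_1-E_2$. This proves the claim.

Hence $\cS_m$ is open in a projective bundle over an open substack of the stack of iterated blowups. If nonempty, it is smooth and irreducible of dimension $3d+2-\sum(m_i-2)$. So the virtual class of $Y_r$ pushes forward to a positive multiple of $[\cS_m]$.

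The ring $\CH^*(\cS_m)$ is generated by the Chern classes of $V$, the restrictions of $H$ and of the $E_j$ to the points $x_k$, and the hyperplane class $\xi$ of the linear system. On $Y_r$ these restrictions become $c_1(L|_{p_{k1}})$ and $c_1(\cO(D_j)|_{p_{k1}})$. Integrating $H^2\cdot[C]$ over the fibres expresses $\xi$ through $\pi_*c_1(L)^2$ and $c_1(V)$. So all generators are tautological on $Y_r$, and the projection formula concludes the proof.
\end{proof}

The curves just removed include all remaining curves with a $g^1_5$, say $A$. Indeed, the virtual number of divisors $D$ of degree $4$ imposing only three conditions on $|K_C-A|$ is $\binom{11}4-2\binom{11}3+\binom{11}2=55$ \cite[VIII, \S4]{ACGH}. For such a $D$, either $|A+D|$ yields a $g^2_8$, or it defines a nonic with a point of multiplicity at least $4$. \emph{From now on, all curves have gonality at least $6$ and no $g^2_8$.}

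\subsection{Nonics with $A_r$-singularities}
Two types remain, with $t=1$ and $t=0$ triple points. Let $S$ be the blowup of the plane at the triple point if $t=1$, and the plane itself if $t=0$. Let $K$ be its canonical class and $H$ the class of a line. For $t=1$, let $E$ be the exceptional curve and let $\rho\colon S\to\PP^1$ be the ruling, with fibre class $F=H-E$.

The image $C'$ of $C$ in $S$ belongs to $|-3K|$; let $\Phi$ be its equation. Its singularities have the form $y^2=x^{r+1}$, with conductor $(y,x^{\lceil r/2\rceil})$. The conductor ideal $I\subset\cO_S$ defines a local complete intersection $Z$ of length $17-3t$, and $\Phi\in I^2=\Sym^2I$. We have an exact sequence
\begin{equation}\label{adj}
0\to\cO(K)\to I(-2K)\to f_*\omega_C\to0.
\end{equation}
On a curve $\Gamma\subset S$ not containing $C'$, the colength of $\Phi$ is at least the multiplicity of $I^2$. Therefore
\begin{equation}\label{bez}
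\operatorname{length}(Z\cap\Gamma)\le\tfrac12\,C'\cdot\Gamma.
\end{equation}

Put $P=-2K-H$. By \eqref{adj}, the sheaf $I(P)$ has no higher cohomology, and $W=H^0(I(P))=H^0(\omega_C(-H))$ has dimension $4$. We also put
\[\epsilon=h^0(I(P-H))=h^0(\omega_C(-2H)),\qquad k=h^0(I(H-K))=h^0(\omega_C(K+H)).\]
These line bundles on $C$ have degree at most $5$, so $\epsilon\le k\le1$.

In this subsection duals and exterior powers are derived. To a nonzero map $\cB\to I(P)$ from a vector bundle we attach
\[\cN_\cB=\Cone\big(I^\vee(2K)\to\cB^\vee(-H)\big),\]
a sheaf of homological dimension at most $1$. The filtration of the symmetric square gives a triangle
\begin{equation}\label{sym}
\big[\wedge^2\cB\to\cB\otimes I(P)\big]\longrightarrow I^2(2P)\longrightarrow(\wedge^2\cN_\cB)^\vee(-2H)[2].
\end{equation}
We write $\cN$ for the sheaf of rank $3$ attached to $W\otimes\cO$.

If $\epsilon=1$, let $G$ span $H^0(I(P-H))$ and write $W=G\cdot H^0(H)\oplus\CC w$. Let $\cN_0$ be attached to $(G,w)\colon\cO(H)\oplus\cO\to I(P)$. It is a subsheaf of $\cN$ of rank $1$, and the quotient is the pullback of $T_{\PP^2}(-2)$. In particular $H^0(\cN_0(-H))=H^0(\cN(-H))$.

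\begin{lemma}\label{coh}
The sheaves $\cN$ and $\cN(H)$ have no higher cohomology, and $\cN(K+H)$ is acyclic. The sheaf $\cN(-H)$ has $(h^0,h^1,h^2)=(2-2t+k,k,0)$. If $t=1$, then $h^0(\cN)=5$ and $h^1(\cN(-F))=\epsilon$.
\end{lemma}

\begin{proof}
For a divisor $T$, Serre duality and \eqref{adj} identify $\RG(I^\vee(2K+T))[1]$ with the cone of $\RG(S,T-K)\to\RG(C,T-K)$. For $T=0,-H,-F$, the bundle $\cO(T-H)$ is acyclic, so this cone is $\RG(\cN(T))$. For $T=H$ it differs from $\RG(\cN(T))$ only in degree $0$. For $T=K+H$, the map defining $\cN(T)$ induces the dual of the isomorphism $W\simeq\RG(I(P))$. The dimensions follow from Riemann--Roch.
\end{proof}

\begin{lemma}\label{shape}
\begin{itemize}
\item[(a)] Let $t=0$. Then $\cN$ is torsion free. If $\epsilon=0$, it is the cokernel of an injection $\cO^b\to\cO(1)^2\oplus\cO^{b+1}$ with $b\le1$. If $\epsilon=1$, then $\cN_0$ is the cokernel of an injection $\cO^2\to\cO(1)^3$.
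\item[(b)] Let $t=1$. Then $\cR=R\rho_*\cN$ is a vector bundle, and there is an exact sequence
\[0\to\cO(-E)^k\to\rho^*\cR\to\cN\to\cO(-E)^k\to0.\]
A nonzero section of $\cN(-H)$ is not torsion.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a nonzero section of $\cN(-H)$ is torsion. It generates $\cO_\Gamma$ for some divisor $\Gamma$, and dualizing gives a nonzero map $I(P+H)\to\cO_\Gamma(\Gamma-H)$. Let $\Gamma'\le\Gamma$ be the support of its image. That image is $I\cdot\cO_{\Gamma'}(P+H)$, and it has finite colength in $\cO_{\Gamma'}(\Gamma'-H)$. Comparing Euler characteristics and using \eqref{bez}, we get
\begin{equation}\label{tors}
(P+2H-\Gamma')\cdot\Gamma'\le\tfrac12\,C'\cdot\Gamma'.
\end{equation}

(a) The ideal $I$ is $6$-regular and has $h^1(I(4))=2+\epsilon$ minimal syzygies of degree $7$. If $\epsilon=0$, its minimal resolution is
\[0\to\cO(-7)^2\oplus\cO(-6)^{b+1}\to\cO(-6)^b\oplus\cO(-5)^4\to I\to0.\]
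So $\cN$ is the sum of $\cO^{b+1}$ and the cokernel of an injection $\cO^b\to\cO(1)^2$. If this cokernel has torsion, as it does when $b=2$, then some nonzero section of $\cN(-1)$ is killed by a form of degree at most $2$. Then \eqref{tors} reads $(7-e)e\le9e/2$ with $e\in\{1,2\}$, which is false.

If $\epsilon=1$, then $G$ and $w$ are coprime. Indeed, a greatest common divisor of degree $e\in\{1,2,3\}$ would give $17\le(4-e)(5-e)+9e/2$ by \eqref{bez}. Hence $\cN$ is locally free in codimension one, and so it is torsion free. Moreover there are no syzygies of degree at most $6$. So there are exactly two sextic generators, which gives the presentation of $\cN_0$.

(b) For a fibre $F$, Serre duality identifies $\RG(\cN\otimes^L\cO_F)$ with the dual of $\RG(I(-K)|_F)$. This is concentrated in degree $0$, as $Z\cap F$ has length at most $3$. So $\cR$ is a vector bundle. Since $\cN(-H-F)=\cN(K+H)$ is acyclic, we have $R\rho_*\cN(-H)=\cO^k\oplus\cO^k[-1]$. The exact sequence is now the relative Beilinson triangle.

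Finally, let $\cO_\Gamma\subset\cN(-H)$. Then $\rho_*\cO_\Gamma\subset\cO$, so $\Gamma\cdot F\le1$. For $\Gamma'\sim E+aF$, inequality \eqref{tors} reads $3+3a\le\frac32+3a$. For $\Gamma'\sim aF$ it reads $5a\le3a$. Both are false.
\end{proof}

We twist \eqref{sym} by $\cO(K+2H)$, which is acyclic. By Serre duality we get a triangle
\begin{equation}\label{key}
W\otimes\RG(\cN(-H))^*[-1]\longrightarrow\RG(I^2(-3K))\longrightarrow\RG(\wedge^2\cN)^*.
\end{equation}
The first term is also $W\otimes\RG(I(H-K))$, and the first map is multiplication. The connecting map is induced by exterior product with the natural element $n\in W\otimes H^0(\cN(H))$.

\begin{lemma}\label{wedge}
The complex $\RG(\wedge^2\cN)$ is concentrated in degree $0$.
\end{lemma}

\begin{proof}
As $k\le1$, the multiplication $W\otimes H^0(I(H-K))\to H^0(I^2(-3K))$ is injective. By \eqref{key}, there is no cohomology in positive degree.

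If $\cN$ is torsion free, then $\wedge^2\cN$ is a sheaf by the acyclicity lemma. Otherwise $t=k=1$, and by Lemma \ref{shape}(b) the sheaf $\cN$ is the quotient of a vector bundle by $\cO(-E)$. The only cohomology sheaf of $\wedge^2\cN$ in negative degree is then a torsion subsheaf of $\cN(-E)$, placed in degree $-1$. But $H^0(\cN(-E))=H^0(F)\otimes H^0(\cN(-H))$ has no nonzero torsion section.
\end{proof}

We call $\Omega\in H^0(\wedge^2\cN)^*$ \emph{nondegenerate} if there is no nonzero $\psi\in H^0(\cN(-H))$ such that $\Omega$ vanishes on $\psi\wedge H^0(\cN(H))$.

\begin{lemma}\label{nondeg}
The image $\Omega$ of $\Phi$ under \eqref{key} is nondegenerate.
\end{lemma}

\begin{proof}
Let $h$ denote a nonzero element of $H^0(-K-2H)$, a space of dimension $3-t$. Then $h\Phi\in H^0(I^2(2P))$ maps to the functional $h\Omega=\Omega(h\,\cdot\,)$ on $H^0(\wedge^2\cN(K+2H))$. If $\epsilon=1$, let $\Omega_0$ be the restriction of $\Omega$ to $H^0(\wedge^2\cN_0)$. We draw two consequences from \eqref{sym}.

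(i) \emph{We have $h\Omega\ne0$.} Otherwise $h\Phi$ is a nonzero quadratic form in $W$. So the image of $C$ under $|K_C-H|$, a series of degree $11$, lies on a quadric surface. A ruling cuts a pencil of degree at most $5$, which is excluded.

(ii) \emph{If $\epsilon=1$, then $h\Omega_0$ does not vanish for two independent $h$.} Indeed, $h\Omega_0=0$ implies that $h\Phi$ is a constant multiple of $w^2$ modulo $G$. Given two such $h$, some $h\Phi$ would be divisible by $G$. This contradicts the irreducibility of $\Phi$.

Now suppose that $\Omega$ vanishes on $\psi\wedge H^0(\cN(H))$, with $\psi\ne0$.

Let $t=0$ and $\epsilon=0$. By Lemma \ref{shape}(a), the quotient $H^0(\wedge^2\cN(-1))/\psi\wedge H^0(\cN)$ has dimension at most $b+1\le2$. Every $h\Omega$ factors through it, contradicting (i).

Let $t=0$ and $\epsilon=1$. Take $\psi$ as the first generator of $\cN_0$. Then $H^0(\wedge^2\cN_0(-1))/\psi\wedge H^0(\cN_0)$ is the space of linear forms modulo the entries of the last two rows of the $3\times2$ presentation matrix. As $\cN_0$ is torsion free, these entries span a space of dimension at least $2$. This contradicts (ii).

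Let $t=1$, so that $k=1$. Put $\bar\cN=\cN/\psi\cO(H)$ and $\bar\cR=R\rho_*\bar\cN$. By Lemmas \ref{coh} and \ref{shape}, $\bar\cR$ is a sheaf of rank $1$ and degree $1$, with $h^1(\bar\cR(-1))=\epsilon$. So its torsion subsheaf $\tau$ has length at most $1$ if $\epsilon=0$, and length $2$ if $\epsilon=1$. The Beilinson sequence $0\to\rho^*\bar\cR\to\bar\cN\to\cO(-E)\to0$ gives $R\rho_*\wedge^2\bar\cN=\wedge^2\bar\cR$. The kernel of
\[H^0(\wedge^2\cN)\to H^0(\wedge^2\bar\cN)=H^0(\wedge^2\bar\cR)\]
is $\psi\wedge H^0(\cN(H))$. If a linear form $h\in H^0(F)$ kills $\tau$, it follows that $h\Omega=0$, contradicting (i).

Otherwise $\epsilon=1$ and $\tau$ is locally cyclic. The sheaf $\cN_0/\psi\cO(H)$ is the torsion subsheaf $\rho^*\tau$ of $\bar\cN$, and $H^0(\wedge^2\rho^*\tau)=0$. Hence $H^0(\wedge^2\cN_0)=\psi\wedge H^0(\cN_0(H))$ and $\Omega_0=0$, contradicting (ii).
\end{proof}

\begin{proposition}\label{nonic}
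The locus of curves with a $g^2_9$ is good.
\end{proposition}

\begin{proof}
We treat $t=1$ and then $t=0$. Let $\cS_t$ be the reduced stack of maps of the given type, with the triple point marked if $t=1$. It is finitely covered by the stack $Y_t$ from the proof of Proposition \ref{severi}, which has expected dimension $29-t$.

All stacks below are taken modulo $\mathrm{GL}_3$, or modulo the stabilizer of a point. Let $\mathfrak N$ be the stack of pairs $(\cN,W)$, where $\dim W=4$ and $\cN$ is a sheaf of homological dimension at most $1$ such that
\begin{itemize}
\item $\cN(H)$ and $\wedge^2\cN$ have cohomology only in degree $0$;
\item $\cN(K+H)$ is acyclic and $H^2(\cN(-H))=0$.
\end{itemize}
Let $\mathfrak H$ be the open part of the Hilbert scheme of $17-3t$ points where $Z$ is a local complete intersection, $I(P)$ has no higher cohomology, and the attached pair lies in $\mathfrak N$. We recover the sheaf $I$ from $n\in W\otimes H^0(\cN(H))$ by dualizing a cone. So $\mathfrak H$ is a $\gm$-torsor over an open substack of a vector bundle over $\mathfrak N$. We replace $\mathfrak N$ by the image of $\mathfrak H$, which is smooth, irreducible and of finite type.

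Let $\widehat{\mathfrak Y}$ be the stack of pairs $(Z,\Phi)$, with $Z\in\mathfrak H$ and $0\ne\Phi\in H^0(I^2(-3K))$, for which $\Omega$ is nondegenerate. Locally on $\mathfrak N$, represent $W\otimes\RG(\cN(-H))^*$ by a map of vector bundles $\partial\colon\mathcal K^{-1}\to\mathcal K^0$. Represent the connecting map of \eqref{key} by a bilinear map $\beta$ with values in $\mathcal K^0$. Then a pair $(n,\Phi)$ is a triple $(\Omega,n,z)$ such that
\[\beta(\Omega,n)=\partial z.\]
We read this as a linear equation for $(n,z)$, with $\Omega$ fixed. The linear structure does not depend on the choices, since it is given by the scalars acting on $W$. Nondegeneracy of $\Omega$ says exactly that the equation has full rank.

Thus $\widehat{\mathfrak Y}$ is obtained from $\mathfrak N$ by taking vector bundles, open substacks and a $\gm$-torsor. It is smooth and irreducible, and all its classes come from $\mathfrak N$. In particular they come from $\mathfrak H$. The quotient $\mathfrak Y$ of $\widehat{\mathfrak Y}$ by scaling $\Phi$ has dimension
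\[2(17-3t)+\chi(I^2(-3K))-1-(8-2t)=29-t.\]
By Lemmas \ref{coh}, \ref{wedge} and \ref{nondeg}, the conductor defines a map $\cS_t\to\mathfrak Y$. Up to the normalization of $L$, it is an open immersion by Lemma \ref{zmt}.

The Hilbert scheme of $S$ has a cell decomposition, and its Chow ring is generated by the K\"unneth components of $\operatorname{ch}(\cO_Z)$ \cite{ES,Mar}. By the graded Nakayama lemma, the same holds equivariantly over the Chow ring of the classifying stack. By \eqref{adj} and GRR, these classes become tautological on $Y_t$. So does the hyperplane class $\xi$, as in Proposition \ref{severi}. We conclude as we did there.
\end{proof}

\section{Curves of degree $13$ in $\PP^4$}

The remaining curves have no $g^2_9$ and have gonality at least $6$. Let $A\in W^1_7(C)$ and $L=\omega_C\otimes A^{-1}$. Then $h^0(A)=2$, and $V=H^0(L)$ embeds $C$ in $\PP^4$. A line meets $C$ in length at most $3$, and a plane in length at most $7$. We use the following fact \cite[Lemma 34]{BGI}.
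\begin{itemize}
\item[$(*)$] A scheme of length at most $2n+1$, with no collinear subscheme of length $n+2$, imposes independent conditions on forms of degree $n$.
\end{itemize}
Let $T$ be the restriction of $T_{\PP^4}(-1)$ to $C$. It is the cokernel of the coordinate vector $p\colon L^{-1}\to V^*\otimes\cO_C$.

\subsection{Cubic normality}
Put $R_j=H^0(\wedge^jT\otimes A)/\big(\wedge^jV^*\cdot H^0(A)\big)$. By the Euler sequence and Serre duality, $R_1$ is dual to the cokernel of $\Sym^2V\to H^0(L^2)$. So $\dim R_1$ exceeds the number of independent quadrics containing $C$ by one.

\begin{lemma}\label{cubic}
Suppose that $C$ lies on at most one quadric. Then the product $V^*\otimes R_1\to R_2$ is injective, and $\Sym^3V\to H^0(L^3)$ is surjective.
\end{lemma}

\begin{proof}
As $\dim R_1\le2$, an element of the kernel gives a relation $v_1\wedge f_1+v_2\wedge f_2=\omega$. Here $v_1,v_2\in V^*$ are independent, $f_i\in H^0(T\otimes A)$, and $\omega\in\wedge^2V^*\otimes H^0(A)$. Any two bivectors in the three-dimensional space $V^*/\langle v_1,v_2\rangle$ have a common factor $v_3$. So, after changing the $f_i$ by elements of $V^*\otimes H^0(A)$, we get $\sum_{i\le3}v_i\wedge f_i=0$.

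By Cartan's lemma, $f_i=\sum g_{ij}v_j$ for a symmetric matrix $g$ of rational sections of $A$. Let $Z$ be the intersection of $C$ with the plane spanned by the $v_i$. The $g_{ij}$ have poles at most on $Z$, and the polar part of each row is a multiple of $(p_1,p_2,p_3)$. By symmetry, the polar part of $g_{ij}$ is $\gamma p_ip_j$ for some $\gamma\in H^0(\omega_Z\otimes L^{-3})$. The residue theorem, applied to $g_{ij}l$ with $l\in V$, shows that $\gamma$ annihilates all cubics. By $(*)$ we get $\gamma=0$. So the $f_i$ vanish in $R_1$.

Now let $\theta\in H^0(L^3)^*=H^1(A\otimes L^{-2})$ annihilate the cubics. Consider the exact sequence
\[H^0(T\otimes A\otimes L^{-1})\to H^1(A\otimes L^{-2})\to V^*\otimes H^1(A\otimes L^{-1})\to H^1(T\otimes A\otimes L^{-1}).\]
The image of $\theta$ lies in $V^*\otimes R_1$ and maps to zero in $R_2\subset H^1(T\otimes A\otimes L^{-1})$. So this image is zero, and it suffices to show that the first term vanishes. An element of that term is some $\omega\in\wedge^2V^*\otimes H^0(A)$ with $p\wedge\omega=0$. If $\omega\ne0$, the moving points of a general divisor of $|A|$ are collinear. There are at least six of them, which is impossible.
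\end{proof}

\subsection{Description of the curves on a singular quadric}
If $C$ lies on a singular quadric, one of its rulings cuts a pencil $B$ of degree $6$ with $h^0(L-B)=2$. Let $\alpha\colon C\to\PP^1$ be the corresponding map. The nonnegative part $\cE$ of $\alpha_*L$ is $\cO(1)^2\oplus\cO$ or $\cO(2)\oplus\cO^2$. The quotient $\cR_1=\alpha_*L/\cE$ has rank $3$ and degree $-5$.

The curve embeds in the scroll $\rho\colon X=\PP\cE\to\PP^1$; let $I$ be its ideal. We write $L$ and $B$ also for the hyperplane and fibre classes of $X$. Then $K_X=-3L$. Put $M=\ker(\rho^*\cE\to\cO(L))$.

\begin{lemma}\label{scroll}
Put $U_0=H^1(I(2L+B))$, $U_1=H^1(I(2L))$ and $\cR_3=R\rho_*I(3L)$. Then $\dim U_i=2$ and $\cR_3\simeq\cO\oplus\cO(-1)^3$. There is a canonical resolution $0\to\cA\to\cB\to I(3L)\to0$, with
\[0\to\rho^*\cR_3\to\cB\to U_0\otimes M(-B)\to0,\qquad 0\to U_1\otimes M(-2B)\to\cA\to\rho^*\cR_1\otimes\wedge^2M\to0.\]
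Moreover $\Ext^1(\cA,\cB)=0$.
\end{lemma}

\begin{proof}
The map $\Sym^2\cE\to\alpha_*L^2$, between bundles of rank $6$ and degrees $8$ and $10$, has rank at least $5$ on every fibre by $(*)$. Suppose that it is not injective. Then it has cokernel $\cO(j)$ and kernel $\cO(j-2)$ for some $j$. The quotient map is a section of $\omega_\alpha\otimes L^{-2}(jB)$, a bundle of degree $6+6j$. At a zero of this section, the remaining five points of the fibre would contradict $(*)$. So $j=-1$.

Thus $\rho_*I(2L)$ is $0$ or $\cO(-3)$. Hence $I(2L)$ and $I(2L+B)$ have only $H^1$, of dimension $2$. In particular $C$ lies on only one quadric, and $H^1(I(3L))=0$ by Lemma \ref{cubic}. By $(*)$, $\cR_3$ is a bundle of rank $4$ and degree $-3$, so it is as stated.

The relative Beilinson filtration of $I(3L)$ has pieces $\rho^*R\rho_*I((3-i)L)\otimes\wedge^iM[i]$, for $i=0,1,2$. Here $R\rho_*I(L)=\cR_1[-1]$ and $R\rho_*I(2L)[1]=[U_1\otimes\cO(-2)\to U_0\otimes\cO(-1)]$. This gives the resolution.

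For the last claim it suffices to prove that $\Ext^1(\cA,G)=0$ for $G=\cO$, $\cO(-B)$ and $M(-B)$. We use the exact sequence
\[\Ext^1(\cB,G)\to\Ext^1(\cA,G)\to\Ext^2(I(3L),G)=H^1(I\otimes G^\vee)^*.\]
The right term clearly vanishes in the first two cases. In the third, $H^0(X,M^\vee(B))$ has dimension $4$ and injects into $H^0(C,M^\vee(B))$, while $H^1(X,M^\vee(B))=0$. A trivial summand of $\cE$ gives a section of $M^\vee$, which vanishes on a curve contracted by $L$. That curve meets $C$ in a divisor $D$ of degree at most $1$. So $M^\vee(B)|_C$ is an extension of $L-B-D$ by $B+D$, and it has at most $4$ sections. Thus the right term vanishes.

The graded pieces of $\cB$ show that the left term vanishes, except possibly when $G=\cO(-B)$ and $\cE=\cO(2)\oplus\cO^2$. In that case it is dual to the kernel of the extension class
\[U_0\to H^1(\cE^\vee\otimes\cR_3(1))=H^1(I(3L-B)).\]
By the relative Euler sequence, this map is multiplication by the equation of the surface $\Delta\in|L-2B|$. Its kernel is a quotient of $H^0(I(3L-B)|_\Delta)$. This space is contained in $H^0(\Delta,3L-B)=H^0(\PP^1\times\PP^1,\cO(3,-1))=0$.
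\end{proof}

\begin{proposition}\label{sing}
The locus of Proposition \ref{nonic} remains good after adding the curves with a $g^4_{13}$ on a singular quadric.
\end{proposition}

\begin{proof}
The locus $\cG^1_6\times_U\cP^{13}$ has expected dimension $40$. The bundle $\alpha_*L$ maps it to the stack of bundles $G$ on $\PP^1$ with $h^0(G)\le5$ and $h^0(G(-1))\le2$. Both equalities hold exactly on the smooth closed substack $\Sigma$ of extensions of $\cR_1$ by $\cE$. It has codimension $-\chi(\cE^\vee\otimes\cR_1)=12$.

The preimage of $\Sigma$ is the stack of the curves $C\subset X$. The resolution in Lemma \ref{scroll} comes from a semiorthogonal decomposition, so it is unique and exists in families. Up to a $\gm$-torsor, we may therefore choose a curve in three steps.
\begin{enumerate}
\item Choose $\cE,\cR_1,\cR_3,U_0,U_1$.
\item Choose the extensions $\cA$ and $\cB$. These form vector bundle stacks, because the sheaves of homomorphisms involved have no higher direct images on $\PP^1$.
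\item Choose a point in an open substack of $\Hom(\cA,\cB)$, which is a vector bundle where $\Ext^1(\cA,\cB)=0$.
\end{enumerate}
Hence the preimage of $\Sigma$ is smooth and irreducible. Adding up Euler characteristics, its dimension is $-K_X\cdot C-\chi(T_X)=39-11=28$. Its Chow ring is generated by the classes of the objects in the first step. By GRR, those of $\cR_3,U_0,U_1$ are polynomials in tautological classes and classes of $\cE$. So Lemma \ref{locus}(b) applies.
\end{proof}

\subsection{Description of the curves on a smooth quadric}

\begin{proposition}\label{smooth}
The locus of Proposition \ref{sing} remains good after adding the curves with a $g^4_{13}$ on any quadric.
\end{proposition}

\begin{proof}
Let $Y$ be the locus of quadrics $Q\supset C$ in the projectivization of $\Sym^2V$ over $\cG^4_{13}$. Its expected dimension is $31+14-16=29$. Over $U$ the quadric is smooth, and hence unique. Let $I$ be the ideal of $C$ in $Q$, let $\cS\subset\cO_Q^4$ be the spinor bundle, and put $M=\ker(V\otimes\cO_Q\to\cO(1))$.

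The collection $(\cO(-1),\cS,M,\cO)$ is a mutation of Kapranov's full exceptional collection \cite{Kap}. The multiplicity complexes of $I(3)$ with respect to it are
\[\RG(I(1))[3],\qquad\RG(I\otimes\cS(2))[2],\qquad\RG(I(2))[1],\qquad\RG(I(3)).\]
The first is $\CC^2[1]$ and the third is $\CC^2$. The fourth is $\CC$ by Lemma \ref{cubic}.

For the second, $H^0(I\otimes\cS(2))\subset H^0(I(2))^4=0$, and $H^2(I\otimes\cS(2))$ is dual to $H^0(C,\cS\otimes A)$. A nonzero map $A^{-1}\to\cS|_C$ lands in $N\otimes\cO_C$ for a two-dimensional subspace $N\subset\CC^4$. The determinant of $\cS\to(\CC^4/N)\otimes\cO_Q$ would then be a nonzero linear form vanishing on $C$. So the second complex is $\CC^3[1]$.

There are no nontrivial extensions of $M$ by $\cO$, or of $\cO(-1)$ by $\cS$. We obtain a resolution
\[0\to\cA=\cO(-1)^2\oplus\cS^3\longrightarrow\cB=M^2\oplus\cO\longrightarrow I(3)\to0,\]
unique up to unique isomorphism. The space $\Hom(\cA,\cB)$ has dimension $90$, and the automorphism groups of $\cA$ and $\cB$ have dimensions $37$ and $15$. So $Y$ is smooth and irreducible of dimension $90-52+1-10=29$.

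Its Chow ring is generated by the Chern classes of the four multiplicity spaces and by the characteristic classes of $\mathrm{Sp}_4\times\gm$. The latter are polynomials in the Chern classes of $V$. Since $Q$ has odd dimension, its equivariant Chow ring is generated over them by the hyperplane class. So GRR shows that the former are tautological too, and Lemma \ref{locus}(a) applies.
\end{proof}

\subsection{Description of the open stratum}
Now no $g^4_{13}$ lies on a quadric. Let $D=p_1+\dots+p_7$ be the universal divisor over $\cC^7$. Let $Y\subset\PP H^0(\cO_D(D))$ be the locus where the universal line $\ell$ maps to zero in $H^1(\cO_C)$. It has expected dimension $32$, and it surjects onto $U$ because every curve of genus $11$ has a $g^1_7$.

In families we put $A=\cO(D)\otimes\ell^{-1}$ and $L=\omega_C(D)\otimes A^{-2}$, so that $A|_D$ has a distinguished section $u$. On a fibre, let $s\in H^0(A)$ be an equation of $D$. Put
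\[P^j=H^0(D,\wedge^jT\otimes A),\qquad\Lambda^j=\operatorname{im}\big(H^0(C,\wedge^jT\otimes A)\to P^j\big).\]
Since $L\otimes A^2|_D=\omega_D$, the residue gives perfect pairings $P^j\times P^{4-j}\to\det V^*$. In particular $P^2$ is a quadratic space of dimension $42$. For $v\in\PP^4\smallsetminus D$, the subspace $v\wedge P^1$ of $P^2$ is Lagrangian.

\begin{lemma}\label{lagr}
\begin{itemize}
\item[(a)] The space $\Lambda^j$ is orthogonal to $\Lambda^{4-j}$. We have $\dim\Lambda^1=6$, and $\Lambda^2$ is Lagrangian.
\item[(b)] The space $\wedge^3V^*\cdot u$ has dimension $10$.
\item[(c)] Write $\Lambda^1=V^*u\oplus\CC f$. Then $\wedge^2V^*\cdot u+V^*\wedge f$ has dimension $15$.
\item[(d)] For $v\notin D$, the dimension of $\Lambda^2\cap(v\wedge P^1)$ is $8$ if $v\in C$, and $6$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\wedge^jT\simeq\wedge^{4-j}T^\vee\otimes L$. As $\Sym^2V$ injects into $H^0(L^2)$, the Koszul complex gives $H^0(\wedge^jT)=\wedge^jV^*$ for $j\le4$. By Serre duality, $H^1(\wedge^jT\otimes A)$ is dual to $H^0(\wedge^{4-j}T)$. Now (a) follows from Riemann--Roch and the residue theorem.

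(b) Suppose that $\eta u=0$ with $0\ne\eta\in\wedge^3V^*$. Then $p\wedge\eta$ vanishes on the moving part $D'$ of $D$, so $D'$ lies in a plane. The pencils in $|D'|$ and $|L-D'|$ then give a quadric containing $C$.

(c) This follows from (b) and Lemma \ref{cubic}.

(d) Let $e=1$ if $v\in C$, and $e=0$ otherwise. Let $V_v\subset V$ be the space of forms vanishing at $v$. Put $L_v=L(-ev)$ and $T_v=(V_v^*\otimes\cO_C)/L_v^{-1}$. We have an exact sequence
\[0\to T_v(ev)\to\wedge^2T\to\wedge^2T_v\to0,\]
whose first term agrees with $v\wedge T$ along $D$. As above, $\wedge^2T_v\simeq T_v^\vee\otimes L_v$ has space of sections $\wedge^2V_v^*$. So the sequence is exact on global sections, and $h^0(T_v(ev))=4$. It follows that
\[\Lambda^2\cap(v\wedge P^1)=H^0(T_v(ev)\otimes A)\big/s\,H^0(T_v(ev)).\]
The bundle $T_v(ev)\otimes A$ has Euler characteristic $4+2e$ and is Serre dual to $\wedge^2T_v$. So it has $10+2e$ sections.
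\end{proof}

We now build a stack $\mathfrak T$ from the same data, with no reference to a curve. We choose in turn:
\begin{enumerate}
\item an ordered curvilinear scheme $D$ of length $7$, a line bundle $A$ on $D$, and a vector space $V$ of dimension $5$;
\item a section $u\in H^0(A)$ with $u^2\ne0$;
\item a linear map from $V$ to the hyperplane $(u^2)^\perp\subset H^0(\omega_D\otimes A^{-2})$, which embeds $D$ in $\PP^4$ and satisfies (b);
\item a line $\CC f$ in the $13$-dimensional space $(\wedge^3V^*\cdot u)^\perp/V^*u$, which satisfies (c);
\item a Lagrangian subspace $\Lambda\subset P^2$ containing $\wedge^2V^*\cdot u+V^*\wedge f$, and meeting the spaces $v\wedge P^1$, for $v\notin D$, in even dimension.
\end{enumerate}
The $15$-dimensional space in (5) is isotropic, by (3), (4) and the identity $f\wedge f=0$. The parity condition does not depend on $v$. So the last step is a bundle with fibre one component of $OG(6,12)$. Thus $\mathfrak T$ is smooth and connected, of dimension
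\[(-7-25)+7+30+12+15=32.\]

\begin{proposition}\label{open}
The map $Y\to\mathfrak T$ given by Lemma \ref{lagr} is an open immersion, and all classes supported on $Y$ are tautological.
\end{proposition}

\begin{proof}
By Lemma \ref{lagr}(d), the image of a point of $Y$ determines $C\subset\PP^4$. So the map is injective on isomorphism classes. Moreover, every automorphism of the image is induced by a unique automorphism of the point of $Y$, up to a unit $a\in\cO_D^*$ with $a^2$ constant and $au=u$. These conditions force $a^2=1$, and they force $a=1$ when $u$ vanishes nowhere. So Lemma \ref{zmt} applies.

By Lemma \ref{curv} and the description of orthogonal Grassmann bundles in \cite{EG}, the ring $\CH^*(\mathfrak T)$ is generated by the $\Delta_{ij}$, the $c_1(A|_{p_i})$, and the Chern classes of $V$, $\CC f$ and $\Lambda$. On $Y$, the bundle $\pi_*A$ is an extension of $\cO$ by $\ell^{-1}$, and $R^1\pi_*L$ is dual to it up to a power of $\ell$. So the Chern classes of $V$ are tautological by GRR. For $j=1,2$, the proof of Lemma \ref{lagr}(a) expresses $\Lambda^j$ in $K$-theory through $R\pi_*(\wedge^jT\otimes A)$, $V$ and $\ell$. Hence all the generators are tautological, and Lemma \ref{locus}(a) applies.
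\end{proof}

\section{The Chow ring of $\cM_{11}$ and Faber's tautological ring}

\begin{theorem}
We have $\CH^*(\cM_{11})=R^*(\cM_{11})$, and this ring is as described in the introduction. The cycle class map $\CH^*(\cM_{11})\to H^{2*}(\cM_{11},\QQ)$ is injective.
\end{theorem}

\begin{proof}
Propositions \ref{tetra}, \ref{covers}, \ref{severi}, \ref{nonic}, \ref{sing} and \ref{smooth} give an increasing sequence of good substacks. The locus of Proposition \ref{open} surjects onto the complement of the last one. So $\cM_{11}$ itself is good.

Faber \cite{Fab2} computed $R^*(\cM_{11})$. It is generated by $\kappa_1,\kappa_2,\kappa_3$ and has the stated Hilbert function. The pairing on it defined by integration against $\lambda_{10}\lambda_{11}$ is perfect. As this pairing factors through cohomology, the cycle class map is injective.
\end{proof}

\appendix
\section{Auxiliary stacks}

By the \emph{classes} of a family of coherent sheaves $G$ on a projective line $\PP V$, we mean the Chern classes of $V$ and of the complexes $\RG(G(j))$.

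\begin{lemma}\label{P1}
These classes generate the Chow ring of any connected open substack of finite type of the stack of pairs $(V,G)$. The same holds for several sheaves on the same line.
\end{lemma}

\begin{proof}
For $j\gg0$ we have the canonical resolution $0\to\cO(-j-1)^a\to\cO(-j)^b\to G\to0$. It identifies the substack with an open substack of a vector bundle over $B(\mathrm{GL}_2\times\mathrm{GL}_a\times\mathrm{GL}_b)$.
\end{proof}

An \emph{ordered curvilinear scheme} of length $n$ is a finite flat family with sections $p_1,\dots,p_n$, locally isomorphic to $\{\prod(x-a_i)=0\}$ with the sections $x=a_i$. The choices of a coordinate $x$ form an open substack of a vector bundle of rank $n$ over their moduli stack, and this open substack is $\mathbb A^n$. So the moduli stack is smooth and connected of dimension $0$.

\begin{lemma}\label{curv}
The Chow ring of the stack of ordered curvilinear schemes with a line bundle $A$ is generated by the divisors $\Delta_{ij}=\{p_i=p_j\}$ and the classes $c_1(A|_{p_i})$.
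\end{lemma}

\begin{proof}
Stratify by the partition recording which points coincide. The closure of a stratum is a transverse intersection of divisors $\Delta_{ij}$. The stratum itself is the classifying stack of a connected solvable group. Its characters are generated by the fibres of $A$ and by the tangent lines at the multiple points, and these tangent lines are restrictions of the bundles $\cO(\Delta_{ij})$. We conclude by excision.
\end{proof}

\begin{lemma}\label{ell}
Let $\mathfrak B$ be an open substack of finite type of the stack of bundles $\cE$, of rank $2$ and fixed degree, on the universal curve $E\to\cM_{1,1}$. Then $\CH^*(\mathfrak B)$ is spanned by the fibre integrals over $E^k$, for $k\ge0$, of classes $\beta\cdot\prod_i\mathrm{pr}_i^*\gamma_i$. Here $\beta\in\CH^*(E^k)$ and each $\gamma_i$ is a polynomial in $c_1(\cE),c_2(\cE)$.
\end{lemma}

\begin{proof}
This is the diagonal argument of \cite{ES,Bea}. For $n\gg0$, the injections $\cE\to\cO(no)^2$ form an open substack of a vector bundle over $\mathfrak B$, whose complement has arbitrarily large codimension. They also form an open substack of a Quot scheme which is smooth and projective over $\cM_{1,1}$. The diagonal of the Quot scheme is a regular zero scheme of the bundle $\Hom(\cE_1,\cO(no)^2/\cE_2)$. Compute its class by GRR and let it act on an arbitrary class as a correspondence. The result has the stated form.
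\end{proof}

\begin{lemma}\label{zmt}
Let $Y$ be a reduced separated Deligne--Mumford stack, let $\mathfrak T$ be a smooth connected quotient stack, and let $\phi\colon Y\to\mathfrak T$ be injective on isomorphism classes of $\CC$-points. Suppose that $\phi$ is injective with image of finite index on all automorphism groups, and bijective on those over a dense open substack of $\mathfrak T$. If every component of $Y$ has dimension at least $\dim\mathfrak T$, then $\phi$ is an open immersion.
\end{lemma}

\begin{proof}
The map is representable, separated and quasi-finite. So every component of $Y$ dominates $\mathfrak T$, and by injectivity there is only one. Then $\phi$ is birational, and Zariski's main theorem applies.
\end{proof}

\end{document}
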